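\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\overline M}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\ps}{\mathrm{ps}}
\newcommand{\Pic}{\operatorname{Pic}}

\title{The $\Q$-factorial contractions of the moduli space of stable pointed curves}
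\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all the contractions of $\MM_{g,n}$ onto $\Q$-factorial projective varieties, for every $g\geq 3$ and $n\geq 0$ in characteristic zero. This answers a question of Gibney, Keel and Morrison for such targets. For $n\geq 1$ the birational ones are indexed by a set of elliptic tail divisors and a hypergraph on the markings that is closed under a Hall-type condition. For $n=0$ there are four birational ones, or six if $g=4$. One member of the list is the ample model of an adjoint divisor but is not a moduli space of pointed local complete intersection curves.
\end{abstract}

\maketitle

\section{Introduction}

Many compactifications of the moduli space $M_{g,n}$ of smooth pointed curves are obtained by contracting part of the boundary of the space $\MM_{g,n}$ of stable curves. Examples are the Satake compactification, Schubert's space of pseudostable curves \cite{Sch} and Hassett's spaces of weighted pointed curves \cite{Has03}. By a \emph{contraction} we mean a surjective morphism with connected fibres onto a normal projective variety, up to isomorphism of the target.

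\begin{question}[Gibney--Keel--Morrison \cite{GKM}]\label{Q:1}
Which contractions does $\MM_{g,n}$ admit?
\end{question}

For $g\geq 2$, it is proved in \cite{GKM} that a non-constant contraction is a forgetful morphism followed by a birational contraction, and that the latter modifies only the boundary. The divisorial contractions of $\MM_g$ of relative Picard number one are studied in \cite[(6.4)]{GKM}. The F-conjecture would have left finitely many explicit candidates for the birational contractions, but Alexeev \cite{Ale} has shown that it is false.

Other work has proceeded by constructing moduli stacks of curves. Smyth \cite{Smy} classified the stable modular compactifications, and Blankers and Bozlee \cite{BB} those by nodal curves with colliding markings. Codogni, Tasin and Viviani \cite{CTV1,CTV2} constructed contractions $\MM_{g,n}\to\MM_{g,n}^T$, decided which of their targets are $\Q$-factorial, and studied them as ample models of adjoint divisors. This led them to ask:

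\begin{question}[Codogni--Tasin--Viviani \cite{CTV2}]\label{Q:2}
Are all the ample models of adjoint divisors on $\MM_{g,n}$ modular?
\end{question}

In this paper we answer Question \ref{Q:1} for all $\Q$-factorial targets. This is the class of varieties in which the minimal model program takes place, and it contains the coarse moduli spaces of all smooth Deligne--Mumford stacks. We do not assume that the target is a moduli space, and we assume nothing about its canonical class. As an application, we answer Question \ref{Q:2} negatively for stacks of local complete intersection curves.

\subsection{Description of the results}

Throughout, the base field is algebraically closed of characteristic zero and $g\geq 3$. A contraction is called \emph{$\Q$-factorial} if its target is. Let $\cA_n$ be the family of all subsets of $[n]=\{1,\dots,n\}$ with at least three elements.

\begin{definition}\label{D:closed}
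A family $\cK\subseteq\cA_n$ \emph{spans} $J\in\cA_n$ if there is a sequence $K_1,\dots,K_{|J|-2}$ of members of $\cK$ contained in $J$, with repetitions allowed, such that the union of any $s\geq 1$ terms has at least $s+2$ elements. The family $\cK$ is \emph{closed} if it contains every set that it spans.
\end{definition}

We write $\Delta_{i,I}$ for the boundary divisor whose general curve has a component of genus $i$ carrying the markings $I$. We set $E_0:=\Delta_{1,\emptyset}$ and $E_k:=\Delta_{1,\{k\}}$ for $k\in[n]$. By the result of \cite{GKM} recalled above, it suffices to list the birational contractions.

\begin{theorem}\label{T:main}
Let $g\geq 3$.
\begin{enumerate}
\item\label{T:main1} Let $n\geq 1$. For every closed family $\cK\subseteq\cA_n$ and every $S\subseteq\{0,1,\dots,n\}$, there is a unique $\Q$-factorial birational contraction $\MM_{g,n}\to X(\cK,S)$ whose exceptional divisors are
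$$\Delta_{0,J}\ \ (J\in\cA_n\setminus\cK)\qquad\text{and}\qquad E_k\ \ (k\in S).$$
Every $\Q$-factorial birational contraction of $\MM_{g,n}$ is one of these.
\item\label{T:main2} The $\Q$-factorial birational contractions of $\MM_g$ are the identity, the contraction onto the space $\MM_g^{\ps}$ of pseudostable curves, and the Stein factorisations of the Torelli morphisms to the perfect cone and Satake compactifications of $A_g$. If $g=4$ there are exactly two more: one contracts $\Delta_2$, and the other contracts $\Delta_1$ and $\Delta_2$.
\end{enumerate}
\end{theorem}

For $n\geq 1$ the list is therefore independent of the genus. It has $4$, $8$, $32$, $672$ members for $n=1,2,3,4$. A family that is stable under enlarging its members is closed, so for $n\geq 6$ the list has more than $2^{\binom{n}{\lfloor n/2\rfloor}}$ members. Hassett's spaces are the $X(\cK,\emptyset)$ in which $\cK$ consists of the sets in $\cA_n$ of weight greater than one. The $\Q$-factorial spaces $\MM_{g,n}^T$ of \cite[Prop.~3.16]{CTV2} are the $X(\cA_n,S)$ with $0\in S$. In general $X(\cK,S)$ does not have quotient singularities (Remark \ref{R:blowup}). Nevertheless, $\Q$-factoriality alone forces a sign on the canonical class.

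\begin{cor}\label{C:mmp}
Let $g\geq 3$ and $n\geq 1$.
\begin{enumerate}[(i)]
\item Every $\Q$-factorial birational contraction of $\MM_{g,n}$ is a composition of $K$-non-positive divisorial contractions, each lowering the Picard number by one. In particular, its target is klt.
\item All these targets admit a birational morphism onto $X(\emptyset,\{0,\dots,n\})$.
\item Exactly $\binom n3+n+1$ divisorial contractions of $\MM_{g,n}$ lower the Picard number by one.
\end{enumerate}
\end{cor}

\begin{cor}[Proposition \ref{P:notmod}]\label{C:notmod}
For all $g\geq 3$ and $n\geq 1$, the variety $X(\cA_n,\{1\})$ is the ample model of an adjoint divisor on $\MM_{g,n}$. It is not the good moduli space of an open substack of the stack of reduced $n$-pointed local complete intersection curves of genus $g$.
\end{cor}

The proof of Theorem \ref{T:main} does not require knowledge of the nef cone. It uses the whole vector space of classes pulled back from the target, including those that are not nef. There are two main observations.

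The first (Lemma \ref{L:high}) is that the push-pull of a $\psi$-class violates the linear relations that hold when a component of genus at least two loses moduli. For unmarked components, the relation comes from the infinitesimal obstruction to semiampleness found by Keel \cite{Kee}.

The second (Lemma \ref{L:rational}) concerns rational tails. To contract $\Delta_{0,J}$ one needs a fibration of $\MM_{0,|J|+1}$, and the fibration theorem of \cite{GKM} does not cover genus zero. We show that $\Q$-factoriality produces classes on $\MM_{0,|J|+1}$ whose top self-intersection must vanish and is a truncated binomial sum. This determines the fibration.

Our results do not describe the contractions with non-$\Q$-factorial target, such as the small ones. They also do not cover $g\leq 2$ or positive characteristic.

\section{Preliminaries: the Picard group and some special curves}\label{S:prel}

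This section fixes notation and states the known results that we use. The standard formulas for tautological classes and their pull-backs can be found in \cite{AC} and \cite[Chap.~XIII, XVII]{ACG}.

A \emph{type} is a pair $x=(i,I)$ with $0\leq i\leq g$ and $I\subseteq[n]$, different from $(0,\emptyset)$ and $(g,[n])$. Types with disjoint sets of markings are added componentwise. We abbreviate $\{k\}$ to $k$ in subscripts. As in \cite{GKM}, we set $\delta_{0,k}=-\psi_k$ and $\delta_{i,I}=\delta_{g-i,I^c}$. Since $g\geq 3$, every class in $\Pic:=\Pic(\MM_{g,n})_\Q$ has a unique expression
$$L=a\lambda-b_{\irr}\delta_{\irr}-\sum b_{i,I}\delta_{i,I},$$
where the sum is over types up to complement. We regard $a$, $b_{\irr}$ and $b_{i,I}=b_{g-i,I^c}$ as linear coordinates on $\Pic$. The class $L$ is \emph{adjoint} in the sense of \cite[Def.~4.1]{CTV2} if $a\geq 13$ and all its $b$-coordinates lie in $[1,2]$.

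The degrees on the F-curves are the following linear forms \cite[Thm.~2.1]{GKM}:
\begin{enumerate}[(F1)]
\item $e_0:=a-12b_{\irr}+b_{1,\emptyset}$;
\item $b_{\irr}$;
\item $b_x$, for every type $x$;
\item $2b_{\irr}-b_{i,I}$, for $1\leq i\leq g-1$;
\item $b_x+b_y-b_{x+y}$, for types $x,y$ whose sum has genus at most $g-1$;
\item $b_x+b_y+b_z+b_w-b_{x+y}-b_{x+z}-b_{x+w}$, for types with $x+y+z+w=(g,[n])$.
\end{enumerate}
The divisor $E_0$ is covered by curves whose class is a positive multiple of $e_0$, obtained by varying the elliptic tail. For $k\in[n]$, the divisor $E_k$ is covered by the curves obtained by moving the $k$-th point along a fixed elliptic tail. Their class is
$$e_k:=b_{0,k}+b_{1,k}-b_{1,\emptyset},$$
which is the form (F5) for $x=(0,k)$ and $y=(g-1,[n]\setminus k)$.

Let $\pi_T\colon\MM_{g,n}\to\MM_{g,T}$ be the morphism that keeps only the markings in $T$. Let $\phi\colon\MM_{0,g+n}\to\MM_{g,n}$ be the morphism that attaches a fixed nodal genus one tail at each of $g$ points.

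\begin{fact}[{\cite[(0.3), (0.9)--(0.11)]{GKM}}]\label{F:GKM}
\leavevmode
\begin{enumerate}[(i)]
\item A class $L$ is nef if and only if the forms {\rm(F1)--(F5)} are non-negative on $L$ and $\phi^*L$ is nef.
\item For $h\geq 2$ and $m\geq 1$, a nef class on $\MM_{h,m}$ is big or is pulled back along a morphism forgetting one point. The space $\MM_h$ has no non-trivial fibration.
\item The exceptional locus of a birational contraction of $\MM_{g,n}$ lies in the boundary.
\end{enumerate}
\end{fact}

We next describe the restriction of a class to rational tails. Define linear forms $\beta_K$ on $\Pic$, for $\emptyset\neq K\subseteq[n]$, by
\begin{equation}\label{E:beta}
b_{0,I}=\sum_{\emptyset\neq K\subseteq I}\beta_K\qquad(\emptyset\neq I\subseteq[n]).
\end{equation}
For $J\in\cA_n$, let $Z_J:=\MM_{0,J\cup\{*\}}$, which has dimension $|J|-2$. For $\emptyset\neq K\subseteq J$, consider on $Z_J$ the class
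$$H_K:=\psi_*-\sum_{K\subseteq I\subsetneq J}\delta_{0,I}.$$
It is zero if $|K|\leq 2$. If $|K|\geq 3$, it is the pull-back of $\psi_*$ from $Z_K$. The restriction of $L\in\Pic$ to the factor $Z_J$ of $\Delta_{0,J}$ is
\begin{equation}\label{E:tail}
L|_{Z_J}=b_{0,J}\psi_*-\sum_{\emptyset\neq I\subsetneq J}b_{0,I}\delta_{0,I}=\sum_{K\subseteq J,\ |K|\geq 3}\beta_K(L)\,H_K .
\end{equation}

\begin{fact}\label{F:Kap}
\leavevmode
\begin{enumerate}[(i)]
\item {\rm(\cite{Kap})} The class $H_J$ defines a birational morphism $Z_J\to\PP^{|J|-2}$, which is an open immersion on the interior. For $|K|\geq 3$, the class $H_K$ defines the composite of this morphism with a linear projection onto $\PP^{|K|-2}$.
\item {\rm(\cite[Thm.~3.2]{CT}, \cite[Thm.~1]{BELL})} The intersection number $H_{K_1}\cdots H_{K_{|J|-2}}$ is $1$ if the union of any $s\geq 1$ of the $K_j$ has at least $s+2$ elements. It is $0$ otherwise.
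\end{enumerate}
\end{fact}

For a birational contraction $f\colon\MM_{g,n}\to X$, we put $U_f:=f^*\Pic(X)_\Q$ and denote by $\cE_f$ the set of exceptional prime divisors. The space $U_f$ determines $f$, because the contracted curves are exactly those orthogonal to it. We call a coordinate \emph{free} if it is not the coefficient of a member of $\cE_f$. In particular, $a$ and the $b_{0,k}$ are always free.

\begin{lemma}\label{L:Qfact}
\leavevmode
\begin{enumerate}[(i)]
\item We have $U_f\cap\langle\cE_f\rangle=0$, and $f$ is $\Q$-factorial if and only if $\Pic=U_f\oplus\langle\cE_f\rangle$. In this case, the free coordinates form a basis of the dual of $U_f$.
\item Let $V\subseteq\Pic$ be spanned by finitely many semiample classes whose sum is big. Let $\cE$ be a set of $\operatorname{codim}V$ boundary divisors, on each of which every class in $V$ has zero top self-intersection. Then there is a $\Q$-factorial birational contraction $f$ with $U_f=V$ and $\cE_f=\cE$.
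\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of the surjection $f_*\colon\Pic\to\operatorname{Cl}(X)_\Q$ is $\langle\cE_f\rangle$, and $f_*$ maps $U_f$ isomorphically onto $\Pic(X)_\Q$. Moreover $\cE_f$ consists of boundary divisors, by Fact \ref{F:GKM}(iii). This proves (i).

For (ii), let $f$ be the Stein factorisation of the product of the morphisms given by the semiample classes. Then $f$ is birational, $V\subseteq U_f$ and $\cE\subseteq\cE_f$. By (i) and a dimension count, both inclusions are equalities and $f$ is $\Q$-factorial.
\end{proof}

\section{The exceptional divisors of a \texorpdfstring{$\Q$}{Q}-factorial contraction}\label{S:nec}

In this section we show that there are no contractions other than those of Theorem \ref{T:main}\eqref{T:main1}. We assume $n\geq 1$, fix a $\Q$-factorial birational contraction $f\colon\MM_{g,n}\to X$, and write $U=U_f$. Let $U^+\subset U$ be the open cone of pull-backs of ample classes. A linear form that vanishes on $U^+$ vanishes on $U$. If it is non-negative on $U^+$ and not identically zero, it is positive on $U^+$.

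Each boundary divisor is a finite image of $\MM_{g-1,n+2}$ or of a product $\MM_{i,I\cup\{*\}}\times\MM_{g-i,I^c\cup\{*\}}$. We call these moduli spaces its \emph{factors}. A factor is \emph{collapsed} if it has positive dimension and the classes in $U^+$ are not big on it. A class restricts to the product as a sum of pull-backs from the two factors. Hence a boundary divisor is exceptional if and only if one of its factors is collapsed. We treat the factors according to their genus.

\subsection{Factors of genus at least two}

The following lemma adapts the argument of Keel \cite[\S3]{Kee}. It depends on the characteristic being zero.

\begin{lemma}\label{L:Keel}
Let $D\in\Pic$ be semiample, let $\Delta_{i,\emptyset}$ be a boundary divisor with $i\geq 2$, and let $k\in[n]$. If $b_{i,\emptyset}(D)=0$, then $b_{0,k}(D)=b_{i,k}(D)$.
\end{lemma}

\begin{proof}
Let $C$ be a smooth curve of genus $i$. Map $C\times C$ to $\MM_{i,2}$, and then to $\MM_{g,n}$ as follows. The first point is labelled $k$. At the second point we attach a fixed smooth curve of genus $g-i$ carrying the other markings, and we stabilise.

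Let $\Gamma\subset C\times C$ be the diagonal. The two $\psi$-classes of $\MM_{i,2}$ pull back to $\Psi_j:=p_j^*K_C+\Gamma$, for $j=1,2$. Since $b_{i,\emptyset}(D)=0$, the class $D$ pulls back to $b_{0,k}\Psi_1+b_{i,k}\Psi_2$.

Both $\Psi_j$ are trivial on $\Gamma$. Hence they define classes $\theta_j$ in
$$\ker\big(\Pic(2\Gamma)\to\Pic(\Gamma)\big)=H^1(C,K_C).$$
The involution of $C\times C$ exchanges $\Psi_1$ and $\Psi_2$, and it acts by $-1$ on the conormal bundle of $\Gamma$. Thus $\theta_2=-\theta_1$. Up to sign, $\theta_1-\theta_2$ is the Atiyah class of $K_C$, which is non-zero because $\deg K_C\neq 0$.

A sufficiently divisible multiple of $D$ has a section that vanishes nowhere on $\Gamma$, so this multiple is trivial on $2\Gamma$. Therefore $(b_{0,k}-b_{i,k})\theta_1=0$, and the lemma follows.
\end{proof}

\begin{lemma}\label{L:high}
No factor of genus at least two is collapsed.
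\end{lemma}

\begin{proof}
For $k\in[n]$, put $\widetilde\psi_k:=f^*f_*\psi_k\in U$. Since $\psi_k$ is nef, the negativity lemma \cite[Lemma~3.39]{KM} shows that $\widetilde\psi_k-\psi_k$ is an effective sum of exceptional divisors. Thus
\begin{equation}\label{E:psi}
b_{0,k}(\widetilde\psi_k)=1,\quad\text{and every other $b$-coordinate of $\widetilde\psi_k$ is}\leq 0.
\end{equation}

Suppose that a factor $Z$ of genus at least two is collapsed. By Fact \ref{F:GKM}(ii), each class in $U^+$ restricts on $Z$ to a pull-back along the morphism forgetting some point $p$. Finitely many proper subspaces cannot cover $U^+$, so one point $p$ works for all of $U$.

In such a pull-back, the coefficient of $\psi_p$ is zero. For $q\neq p$, the coefficients of $\psi_q$ and $-\delta_{0,\{p,q\}}$ are equal. These coefficients are well defined also in genus two, where the unique relation among the tautological classes does not involve them. There are three cases.
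\begin{itemize}
\item The point $p$ is a marking $k\in[n]$. Then $b_{0,k}=0$ on $U$.
\item The point $p$ is a branch of the node, and $Z$ carries a marking $k\in[n]$. Then $b_{0,k}=b_{\irr}$ on $U$ if $Z$ is the factor of $\Delta_{\irr}$, and $b_{0,k}=b_{i,I\setminus k}$ on $U$ if $Z=\MM_{i,I\cup\{*\}}$.
\item The factor is $Z=\MM_{i,\{*\}}$. Then $b_{i,\emptyset}=0$ on $U$. By Lemma \ref{L:Keel}, we get $b_{0,k}=b_{i,k}$ on $U$ for every $k\in[n]$.
\end{itemize}
Each case contradicts \eqref{E:psi}.
\end{proof}

In particular, $\Delta_{\irr}$ and the divisors $\Delta_{0,\{k,l\}}$ are not exceptional.

\subsection{Factors of genus one}

\begin{lemma}\label{L:elliptic}
If $\Delta_{1,I}$ is exceptional, then $|I|\leq 1$. If $E_k$ is exceptional for some $0\leq k\leq n$, then $e_k=0$ on $U$.
\end{lemma}

\begin{proof}
Suppose that $\Delta_{1,I}$ is exceptional, and put $P=I\cup\{*\}$. By Lemma \ref{L:high}, the factor $Z=\MM_{1,P}$ is collapsed. For $I=\emptyset$ this says that $e_0=0$ on $U$. Assume from now on that $I\neq\emptyset$.

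\underline{Step I}: on $U$ we have
\begin{equation}\label{E:isolated}
b_{0,k}+b_{1,I}-b_{1,I\setminus k}=0\qquad\text{for every }k\in I.
\end{equation}

We argue as in the genus one case of \cite[(0.9)]{GKM}. Fix $D\in U^+$. For $T\subseteq I$, put $b(T)=b_{0,T}$ if $T\neq\emptyset$, and put $b(T\cup\{*\})=b_{1,I\setminus T}$. For $\emptyset\neq T\subseteq P$, let
$$c(T):=\sum_{p\in T}b(\{p\})-b(T).$$
The function $c$ vanishes on singletons and is superadditive by (F5). Hence it is non-negative and monotone. On $Z$ we have $\delta_{\irr}=12\lambda$ and $\psi_p=\lambda+\sum_{T\ni p,\,|T|\geq 2}\delta_{0,T}$. These relations give
$$D|_Z=\big(e_0(D)+c(P)\big)\lambda+\sum_{|T|\geq 2}c(T)\,\delta_{0,T}.$$

Let $G$ be the graph on $P$ whose edges are the pairs $T$ with $c(T)>0$, and suppose that $G$ is connected. Then $\prod_{T\in G}\pi_T\colon Z\to\prod_{T\in G}\MM_{1,T}$ is generically finite. The class $\lambda+\delta_{0,T}$ is a $\psi$-class on $\MM_{1,T}$, hence it is big. So $R:=\sum_{T\in G}\pi_T^*(\lambda+\delta_{0,T})$ is big. By the displayed formula, $D|_Z-\varepsilon R$ is effective for small $\varepsilon>0$. This is impossible, since $Z$ is collapsed.

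Thus $G$ is disconnected. For distinct $k,l\in I$, the form $b_{0,k}+b_{0,l}-b_{0,\{k,l\}}$ involves only free coordinates, so it is non-zero on $U$ and positive on $U^+$. Therefore $G$ is complete on $I$, and $*$ is an isolated vertex. This is \eqref{E:isolated}. For $I=\{k\}$ it reads $e_k=0$.

\underline{Step II}: we have $|I|\leq 1$.

Otherwise, choose $I$ minimal such that $|I|\geq 2$ and $\Delta_{1,I}$ is exceptional. Take distinct $k,l\in I$. By \eqref{E:isolated}, on $U$ we have
$$b_{0,k}-b_{0,l}-b_{1,I\setminus k}+b_{1,I\setminus l}=0.$$
These coordinates cannot all be free, so we may assume that $\Delta_{1,I\setminus k}$ is exceptional. By minimality $I=\{k,l\}$, and $e_l=0$ on $U$ by Step I. Adding $e_l=0$ to \eqref{E:isolated} gives $c(P)=0$. This contradicts $c(P)\geq c(\{k,l\})>0$.
\end{proof}

\subsection{Factors of genus zero}

Let $\cK$ be the family of those $J\in\cA_n$ for which $\Delta_{0,J}$ is not exceptional.

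\begin{lemma}\label{L:rational}
If $J\in\cA_n\setminus\cK$, then $\beta_J=0$ on $U$, and $\cK$ does not span $J$.
\end{lemma}

\begin{proof}
We argue by induction on $|J|$, and put $N=|J|-2$. By Lemma \ref{L:high}, the factor $Z_J$ is collapsed. Hence
\begin{equation}\label{E:vanish}
(L|_{Z_J})^N=0\qquad\text{for every }L\in U,
\end{equation}
and through a general point of $Z_J$ there is an irreducible curve $\gamma$ contracted by $f$. Since $H_K$ is nef and $H_J-H_K$ is an effective boundary divisor, we have
$$0\leq H_K\cdot\gamma\leq H_J\cdot\gamma\qquad\text{and}\qquad H_J\cdot\gamma>0.$$

\underline{Claim}: $H_K\cdot\gamma=0$ for every $K\in\cK$ contained in $J$.

By Lemma \ref{L:Qfact}(i), we may prescribe the free coordinates of a class $L\in U$. For each $I\subsetneq J$ with $b_{0,I}$ free, we take $b_{0,I}(L)=1$ if $K\subseteq I$, and $b_{0,I}(L)=0$ otherwise. For the remaining $I\subsetneq J$, the inductive hypothesis gives $\beta_I(L)=0$. Solving \eqref{E:beta} in order of increasing $|I|$, we find that $\beta_K(L)=1$ and that $\beta_I(L)=0$ for every other $I\subsetneq J$.

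By \eqref{E:tail} and the equality $L\cdot\gamma=0$, it follows that
$$L|_{Z_J}=H_K-cH_J,\qquad\text{where }c=\frac{H_K\cdot\gamma}{H_J\cdot\gamma}\in[0,1].$$
Suppose that $c>0$, and put $t=1/c\geq 1$ and $r=|K|-2<N$. By Fact \ref{F:Kap}(ii), the number $H_K^jH_J^{N-j}$ is $1$ for $j\leq r$ and $0$ for $j>r$. Therefore
$$(L|_{Z_J})^N=(-1)^{N+r}c^NP_{N,r},\qquad\text{where }P_{N,r}:=(-1)^r\sum_{j=0}^r\binom Nj(-t)^j.$$
We have $P_{N,0}=1$, and Pascal's rule gives
$$P_{N,r}=\binom{N-1}{r}t^r+(t-1)P_{N-1,r-1}.$$
Hence $P_{N,r}>0$ whenever $r<N$. This contradicts \eqref{E:vanish}, so $c=0$ and the Claim is proved.

Now let $L\in U$ be arbitrary. The Claim, the inductive hypothesis and \eqref{E:tail} give $0=L\cdot\gamma=\beta_J(L)\,H_J\cdot\gamma$. Thus $\beta_J(L)=0$.

Finally, the nef class $\sum_{K\in\cK,\,K\subseteq J}H_K$ is trivial on a curve through a general point of $Z_J$, so its top self-intersection vanishes. By Fact \ref{F:Kap}(ii), the family $\cK$ does not span $J$.
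\end{proof}

For arbitrary $\cK\subseteq\cA_n$ and $S\subseteq\{0,\dots,n\}$, define
$$U(\cK,S):=\{L\in\Pic:\ \beta_J(L)=0\text{ for }J\in\cA_n\setminus\cK,\ \ e_k(L)=0\text{ for }k\in S\}.$$
The forms $\beta_J$ (for $J\in\cA_n$) and $e_0,\dots,e_n$ are linearly independent. Hence this space has codimension $|\cA_n\setminus\cK|+|S|$.

\begin{proposition}\label{P:nec}
The exceptional divisors of $f$ are the $\Delta_{0,J}$ with $J\in\cA_n\setminus\cK$ and the $E_k$ with $k\in S$, for a closed family $\cK$ and a subset $S\subseteq\{0,\dots,n\}$. Moreover $U_f=U(\cK,S)$.
\end{proposition}

\begin{proof}
Lemmas \ref{L:high}, \ref{L:elliptic} and \ref{L:rational} give the first assertion and the inclusion $U_f\subseteq U(\cK,S)$. The two spaces have the same dimension by Lemma \ref{L:Qfact}(i).
\end{proof}

\section{Construction of the contractions}\label{S:constr}

We now prove that every contraction allowed by Proposition \ref{P:nec} exists, and then we treat the case $n=0$.

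\subsection{The pointed case}

Assume that $n\geq 1$. The canonical class of the coarse moduli space is $K_{\MM_{g,n}}=13\lambda-2\delta+\psi-\delta_{1,\emptyset}$, where $\delta$ is the total boundary and $\psi=\sum\psi_k$. Hence
\begin{equation}\label{E:K}
e_0(K_{\MM_{g,n}})=-8,\qquad e_k(K_{\MM_{g,n}})=0\quad(k\in[n]).
\end{equation}

\begin{lemma}\label{L:semiample}
For $1\leq r\leq n$, let $V_r\subseteq\Pic$ be defined by $\beta_J=0$ for $3\leq|J|\leq r$. Let $V_r^0\subset V_r$ be defined by $e_0=\dots=e_n=0$. Then $V_r^0$ is spanned by semiample classes, and no $b_{0,k}$ vanishes identically on it.
\end{lemma}

\begin{proof}
Let $\rho\colon\MM_{g,n}\to Y$ be the reduction morphism to the coarse Hassett space with all weights equal to $1/r$. By \cite{Has03}, the variety $Y$ is projective with quotient singularities, and the exceptional divisors of $\rho$ are the $\Delta_{0,J}$ with $3\leq|J|\leq r$. By Proposition \ref{P:nec}, we may identify $\Pic(Y)_\Q$ with $V_r$.

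\underline{Step I}: some auxiliary classes.

Let $G$ be a set with $g$ elements. Represent a type $(i,I)$ by a subset of $G\sqcup[n]$, consisting of $I$ and $i$ elements of $G$. Let $w$ be a rational weight function on the unordered pairs of distinct elements of $G\sqcup[n]$, invariant under permutations of $G$. For disjoint subsets $x,y$, let $w(x,y)$ be the total weight of the pairs with one element in each. Define $Q_w\in\Pic$ by $a=b_{\irr}=0$ and $b_x=w(x,x^c)$. It has the following properties.
\begin{itemize}
\item $\phi^*Q_w=0$, because on $\MM_{0,g+n}$ the class $\psi_p+\psi_q$ is the sum of the boundary divisors separating $p$ from $q$.
\item $\beta_J(Q_w)=0$ for $|J|\geq 3$, because $b_{0,I}(Q_w)$ has degree at most two in the indicator vector of $I$.
\item The form (F5) attached to $x,y$ takes the value $2w(x,y)$ on $Q_w$.
\end{itemize}

Let $Q_k$ be the class with weight $1$ on the pairs joining $k$ to $G$, and weight $0$ elsewhere. Then $e_k(Q_k)=2(g-1)$, and $e_l(Q_k)=0$ for $l\in[n]\setminus k$. Also $e_0(\lambda)=1$, and $e_l(\lambda)=0$ for $l\in[n]$. Consequently
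\begin{equation}\label{E:split}
V_r=V_r^0\oplus\langle\lambda,Q_1,\dots,Q_n\rangle,
\end{equation}
and $\phi^*$ vanishes on the second summand.

Next, let $w$ be $2$ on the pairs inside $G$ and $1$ on all other pairs. Set
$$B:=Q_w-2(g+n-2)\delta_{1,\emptyset}-t\delta_{\irr}+u\lambda,$$
where $t\gg 0$ and $u$ is chosen so that $e_0(B)=0$. The class $\phi^*B$ is a positive combination of $\psi$-classes, hence it is nef. The forms (F2)--(F4) are positive on $B$, and so are the forms (F5) with $x+y\neq(g-1,[n])$.

If $x+y=(g-1,[n])$, the value of (F5) on $B$ is at least $2w(x,y)-2(g+n-2)$, and
$$w(x,y)\geq|x|\,|y|\geq g+n-2.$$
Since $g-1\geq 2$, we have $w(x,y)=g+n-2$ only when $x$ or $y$ is a single marking $k$. In that case the form is $e_k$, and its value on $B$ is zero. Thus $B\in V_r^0$, and all the forms (F1)--(F5) other than $e_0,\dots,e_n$ are positive on $B$. In particular $b_{0,k}(B)>0$.

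\underline{Step II}: a non-empty open subset of $V_r^0$ consists of nef classes.

Let $A$ range over a non-empty bounded open set of ample classes on $Y$. Let $A^0$ be the projection of $A$ to $V_r^0$ in \eqref{E:split}. For a fixed $m\gg 0$, the forms (F1)--(F5) are non-negative on all the classes $A^0+mB$. Moreover $\phi^*(A^0+mB)=\phi^*A+m\phi^*B$ is nef. We conclude by Fact \ref{F:GKM}(i).

\underline{Step III}: every class $L$ in this open subset is semiample.

Let $z\in\overline{\operatorname{NE}}(Y)$ be non-zero with $L\cdot z=0$. By Step II, the class $z$ is orthogonal to $V_r^0$. Hence $z=\sum_{k=0}^nz_ke_k$ as a form on $V_r$. The nef classes $\lambda$ and $\pi_{\{k\}}^*\psi_k$ lie in $V_r$, and their degrees on $z$ are $z_0$ and $z_k$. So all the coefficients of $z$ are non-negative.

Put $\Theta=\varepsilon\sum_{k=1}^n\rho(E_k)$, with $\varepsilon>0$ small enough that $(Y,\Theta)$ is klt. The $e_k$ vanish on the exceptional divisors of $\rho$. For $l\in[n]$ we have $e_l(\delta_{1,l})=-1$, and $e_k(\delta_{1,l})=0$ if $k\neq l$. Together with \eqref{E:K}, this gives $(K_Y+\Theta)\cdot z<0$. By Kleiman's criterion, $m'L-(K_Y+\Theta)$ is ample for $m'\gg 0$. The basepoint-free theorem \cite[Thm.~3.3]{KM} shows that $L$ is semiample.
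\end{proof}

We also use the contraction $\Upsilon\colon\MM_{g,n}\to\MM_{g,n}^{\ps}$ of the ray $e_0$, which exists for all $n\geq 0$ (see \cite{HH} and \cite[\S3]{CTV1}). It is $\Q$-factorial, and $U_\Upsilon=\ker e_0$.

\begin{proof}[Proof of Theorem \ref{T:main}\eqref{T:main1}]
Proposition \ref{P:nec} gives uniqueness and shows that the list is complete. For existence, fix a closed family $\cK$ and a subset $S$. We apply Lemma \ref{L:Qfact}(ii) to $V=U(\cK,S)$.

The common kernel of all the $\beta_J$ with $J\in\cA_n$ and all the $e_k$ is $V_n^0$. It is spanned by semiample classes by Lemma \ref{L:semiample}. Moreover, for each one of these forms there is a semiample class on which it is non-zero and all the others vanish.
\begin{itemize}
\item For $e_0$, take $\lambda$.
\item For $e_k$ with $k\in[n]$, take the pull-back of an ample class on $\MM_{g,\{k\}}^{\ps}$.
\item For $\beta_K$, apply Lemma \ref{L:semiample} to $\MM_{g,K}$ with $r=|K|-1$. Choose a semiample class in $V_r^0$ with $\beta_K\neq 0$, and pull it back by $\pi_K$.
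\end{itemize}
The required vanishing follows from $b_{i,I}(\pi_T^*L)=b_{i,I\cap T}(L)$, with the convention $b_{0,\emptyset}=0$.

Hence $V$ has a basis of semiample classes. By (F3) and Lemma \ref{L:semiample}, their sum has $b_{0,k}>0$ for all $k$. It is therefore not pulled back along a forgetful morphism, so it is big by Fact \ref{F:GKM}(ii).

For $k\in S$, the divisor $E_k$ is covered by curves orthogonal to $V$. Since $V$ has a semiample basis, every class in $V$ has zero top self-intersection on $E_k$. For $J\in\cA_n\setminus\cK$ and $L\in V$, formula \eqref{E:tail} expresses $L|_{Z_J}$ in terms of the $H_K$ with $K\in\cK$. As $\cK$ does not span $J$, Fact \ref{F:Kap}(ii) gives $(L|_{Z_J})^{|J|-2}=0$. Thus $L$ has zero top self-intersection on $\Delta_{0,J}$.

We have found $\operatorname{codim}V$ such divisors, and Lemma \ref{L:Qfact}(ii) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:mmp}]
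If $\cK\subseteq\cK'$ and $S\supseteq S'$, then $U(\cK,S)\subseteq U(\cK',S')$. Hence there is a birational morphism $X(\cK',S')\to X(\cK,S)$. This proves (ii).

The contractions in (iii) are $\Q$-factorial with one exceptional divisor, by Lemma \ref{L:Qfact}(i). A set with at least four elements is spanned by its triples through two fixed points. So $\cA_n\setminus\{J\}$ is closed exactly when $|J|=3$, and (iii) follows.

For (i), suppose that $\cK$ is closed and that $J\in\cA_n\setminus\cK$ has maximal size. Then $\cK\cup\{J\}$ is closed. Thus each contraction in the list factors into steps $X'\to X''$ between members of the list, each contracting one divisor $E$.

We claim that $E$ is covered by curves $\gamma$ that are contracted in $X''$ and satisfy $K_{\MM_{g,n}}\cdot\gamma\leq 0$. For $E=E_k$ this is \eqref{E:K}. Let $E=\Delta_{0,J}$ and $X''=X(\cK,S)$. By Fact \ref{F:Kap}, the linear projections of $\PP^{|J|-2}$ indexed by the $K\in\cK$ contained in $J$ have a common fibre of positive dimension through a general point. Let $\gamma\subset Z_J$ be the strict transform of a general line in such a fibre. These rational curves cover $Z_J$, so $K_{Z_J}\cdot\gamma\leq-2$. Since $K_{\MM_{g,n}}|_{Z_J}=K_{Z_J}+H_J$, we get $K_{\MM_{g,n}}\cdot\gamma\leq-1$. This proves the claim.

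Let $f'\colon\MM_{g,n}\to X'$ be the composite of the earlier steps. By induction, $K_{\MM_{g,n}}-f'^*K_{X'}$ is effective and $f'$-exceptional, so it has non-negative degree on $\gamma$. Therefore $K_{X'}\cdot f'_*\gamma\leq 0$, and the step $X'\to X''$ is $K$-non-positive. The negativity lemma continues the induction. Since $\MM_{g,n}$ is klt, so is the final target.
\end{proof}

\begin{remark}\label{R:blowup}
The spaces $X(\cK,\emptyset)$ have a concrete description. On the Hassett stack with all weights $1/n$, consider the locus where the markings in $K$ coincide. Its ideal becomes $\mathcal O(-\sum_{I\supseteq K}\Delta_{0,I})$ on $\M_{g,n}$. For $K\in\cK$, these classes span $U(\cK,\emptyset)$ modulo $V_n$. Hence $X(\cK,\emptyset)$ is the coarse space of the normalised blow-up of the product of these ideals.

For example, the family $\cK=\{\{1,2,3\},\{3,4,5\},\{5,6,1\}\}$ is closed. If $z_k$ is a local coordinate of the $k$-th point, one chart of the blow-up has
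$$z_1-z_3=t_1u_1,\qquad z_3-z_5=t_2u_2,\qquad z_5-z_1=t_3u_3,$$
where $u_1=z_2-z_1$, $u_2=z_4-z_3$ and $u_3=z_6-z_5$. Up to a smooth factor, this chart is the quadric cone $t_1u_1+t_2u_2+t_3u_3=0$, which is not a quotient singularity.
\end{remark}

\subsection{The unpointed case}

Let $n=0$, and write $b_i=b_{i,\emptyset}$ and $\delta_i=\delta_{i,\emptyset}$. We first construct the additional contractions in genus four.

\begin{lemma}\label{L:four}
On $\MM_4$, the class $L_s=(12-s)\lambda-\delta_{\irr}-s\delta_1$ is big and semiample for every rational $s$ close to $1$.
\end{lemma}

\begin{proof}
The class $L_1-\delta_2=11\lambda-\delta$ is the pull-back of an ample class on $\MM_4^{\ps}$ \cite{HH}. Since $L_s-\delta_2\in\ker e_0$, the same holds for $s$ close to $1$. Thus $L_s$ is big, and its stable base locus lies in $\Delta_2$.

In the stack $\M_4$, the divisor $\Delta_2$ is smooth, with \'etale double cover $\M_{2,1}\times\M_{2,1}$. Let $\pi\colon\M_{2,1}\to\M_2$ be the forgetful morphism. On $\M_2$ we have $10\lambda=\delta_{\irr}+2\delta_1$, so $L_s$ restricts on each factor to $(2-s)\pi^*(11\lambda-\delta)$. This class is semiample \cite{Has05}. Hence $L_s$ is nef and $L_s|_{\Delta_2}$ is semiample. It remains to lift the sections of $mL_s|_{\Delta_2}$, for $m$ large and divisible.

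Put $M=mL_s+9\delta_1$. Then
$$M-2\delta_2-K_{\M_4}=(m-2)L_{s'},\qquad s'=\frac{ms-11}{m-2},$$
and this class is nef and big. Kawamata--Viehweg vanishing on the smooth stack $\M_4$ (see \cite{MO}) gives $H^1(\M_4,M-2\delta_2)=0$.

The pull-back of $M-\delta_2$ to the double cover of $\Delta_2$ has the form $N\boxtimes N$. Here $N=\omega_\pi\otimes\pi^*N'$, and $N'$ is an integral combination of $\lambda$, $\delta_{\irr}$ and $\delta_1$. The hyperelliptic involution acts by $-1$ on $\pi_*N=\pi_*\omega_\pi\otimes N'$, so $H^0(N)=0$. By the K\"unneth formula, $H^1(N\boxtimes N)=0$.

It follows that $H^1(\M_4,M-\delta_2)=0$, so every section of $M|_{\Delta_2}$ lifts. Finally, $9\delta_1$ is contained in the fixed part of $|M|$, because $e_0(mL_s+j\delta_1)=-j<0$ for $j>0$. Hence every section of $mL_s|_{\Delta_2}$ lifts as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}\eqref{T:main2}]
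Let $f$ be a $\Q$-factorial birational contraction, and put $U=U_f$. By Fact \ref{F:GKM}(ii), if a factor of genus at least two is collapsed, then the corresponding $b$-coordinate vanishes on $U$. If the genus one factor of $\Delta_1$ is collapsed, then $e_0=0$ on $U$. We distinguish three cases.

$\bullet$ Assume that $b_{\irr}=0$ on $U$. Then all the $b_i$ vanish on $U$ by (F3) and (F4), so $U=\langle\lambda\rangle$.

In the remaining cases $\Delta_{\irr}$ is not exceptional, so $a$ and $b_{\irr}$ are free.

$\bullet$ Assume that $b_1=0$ on $U$. Then all the $b_i$ vanish on $U$ by (F3) and (F5), so $U=\langle\lambda,\delta_{\irr}\rangle$.

$\bullet$ Assume that $b_1$ is not identically zero on $U$. Then either $b_1$ is free, or $b_1=12b_{\irr}-a$ on $U$. Suppose that $\Delta_d$ is exceptional for some $2\leq d\leq g/2$. Then $b_d=0$ on $U$. On the nef classes in $U$, the forms (F5) give
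$$b_{d+1}\leq b_1=b_{g-1}\leq b_{g-1-d}=b_{d+1}.$$
So $b_{d+1}=b_1$ on $U$. If $d+1\leq g-2$, then both factors of $\Delta_{d+1}$ have genus at least two, so $b_{d+1}$ is free. The last equality then contradicts Lemma \ref{L:Qfact}(i). Hence $d=g-2$, which forces $g=4$ and $d=2$. We conclude that $U$ is $\Pic$ or $\ker e_0$, or that $g=4$ and $U$ is $\ker b_2$ or $\ker b_2\cap\ker e_0$.

All these spaces occur. The identity and $\Upsilon$ account for $\Pic$ and $\ker e_0$. For the others we use Lemma \ref{L:Qfact}(ii).

The class $\lambda$ is big and semiample. It defines the morphism to the Satake compactification, which contracts every boundary divisor. The Torelli map to the perfect cone compactification is a morphism \cite{AB}, and $a\lambda-\delta_{\irr}$ is the pull-back of an ample class for $a>12$ \cite{SB}. This morphism contracts every $\Delta_i$ with $i\geq 1$. This gives $\langle\lambda\rangle$ and $\langle\lambda,\delta_{\irr}\rangle$.

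For $g=4$, the classes $L_s$ of Lemma \ref{L:four} span $\ker b_2\cap\ker e_0$, and together with $\lambda$ they span $\ker b_2$. The divisor $\Delta_2$ is covered by curves of class proportional to $b_2$, obtained by moving the node along one component. The divisor $\Delta_1$ is covered by curves of class proportional to $e_0$. This gives the last two contractions.
\end{proof}

\section{An ample model that is not modular}\label{S:mod}

We end with the application to Question \ref{Q:2}. Let $\mathcal U_{g,n}$ be the stack of connected reduced projective local complete intersection curves of arithmetic genus $g$, with $n$ marked points. The points may coincide, and they may be singular. This stack is integral, and the stacks $\M_{g,n}^T$ of \cite{CTV1,CTV2} and the stacks of \cite{Has03,BB} are open in it. We say that a birational model $X$ of $M_{g,n}$ is \emph{lci-modular} if the natural rational map $\mathcal U_{g,n}\dashrightarrow X$ restricts to a good moduli space morphism on some open substack.

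\begin{proposition}\label{P:notmod}
Let $n\geq 1$. Let $L$ be the adjoint divisor with
$$a=20,\qquad b_{0,\{1\}}=b_{1,\{1\}}=1,\qquad b_{1,\emptyset}=2,$$
and all other $b$-coordinates equal to $6/5$. Then the ample model of $L$ is $f\colon\MM_{g,n}\to X:=X(\cA_n,\{1\})$, and $X$ is not lci-modular.
\end{proposition}

\begin{proof}
We have $e_1(L)=0$, so $L\in U_f$. The forms (F1)--(F4) are positive on $L$. A form (F5) is non-negative on $L$, and it vanishes only if $b_x=b_y=1$ and $x+y=(g-1,[n])$. In that case it is $e_1$. The type $(1,\emptyset)$ is not a sum of two types, so every form (F6) is at least $4-18/5>0$ on $L$.

An adjoint divisor on which all the forms (F6) are positive has ample pull-back under $\phi$. This is \cite[Lemma~4.7]{CTV2}, which rests on \cite[Thm.~1.2]{KMc}. Let $D$ be the pull-back of an ample class on $X$. By Fact \ref{F:GKM}(i), the class $L-\varepsilon D$ is nef for small $\varepsilon>0$. Thus $L$ is the pull-back of an ample class on $X$, which proves the first assertion.

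Suppose that $\cX\subseteq\mathcal U_{g,n}$ is open with good moduli space $X$. The form $e_1$ vanishes on the classes pulled back from $\MM_g$. So there is a morphism $X\to\MM_g$, and the rational map $\cX\dashrightarrow\MM_g$ is a morphism.

We claim that every curve in $\cX$ is nodal. A local complete intersection curve singularity other than a node deforms to an ordinary cusp. Indeed, adding suitable linear terms to its equations deforms it to a plane singularity with degenerate quadratic part, and such a singularity deforms to a cusp. Local deformations of the singularities extend to the whole curve. So if the claim failed, $\cX$ would contain a curve whose only singularity is a cusp. The stable limits of the smoothings of such a curve have elliptic tails of arbitrary $j$-invariant. This is impossible, since $\cX\to\MM_g$ is a morphism.

Now stabilise the underlying nodal curve and take the image of the first marked point. This defines a morphism from $\cX$ to the universal stable curve $\M_{g,1}$. Good moduli spaces are universal for morphisms to schemes \cite[Thm.~6.6]{Alp}, so we obtain a morphism $X\to\MM_{g,1}$. Therefore $\pi_{\{1\}}$ factors through $f$. But $f$ contracts the curves of class $e_1$, while $e_1(\pi_{\{1\}}^*\psi_1)=1$. This is a contradiction.
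\end{proof}

\end{document}
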